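\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ass}{Assumption}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Optimal Heavy-Tailed Regression in Polynomial Time\\ under a Small-Ball Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

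\begin{document}
\maketitle

\begin{abstract}
We study linear regression in $\R^d$ when the covariates have only two moments and the noise has only $p\in(1,2]$ moments. For $p=2$, a small-ball condition on the covariates has long been known to suffice for optimal deviation bounds, but the known polynomial-time estimators with such bounds need at least four moments. We close this gap. We give a polynomial-time estimator whose error is of the minimax order $((d+\log(1/\delta))/n+\eps)^{(p-1)/p}$ with probability $1-\delta$, where $\eps$ is the fraction of adversarially corrupted observations. The estimator knows neither $p$ nor the noise level, and the data may be misspecified and martingale dependent. If the covariance is known up to a constant factor, the required sample size is optimal too. If it is entirely unknown and $\eps=0$, the same rate holds once $n\gtrsim d+\log^2(1/\delta)$; under a planted sparse vector conjecture, this condition cannot be relaxed to $n\gtrsim d+\log(1/\delta)$.
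\end{abstract}

\section{Introduction}
Few statistical tasks are as common as fitting a linear model. With $n$ observations in dimension $d$ and Gaussian noise of variance $v$, least squares has prediction error of order $\sqrt{v(d+\log(1/\delta))/n}$ with probability $1-\delta$. Dimension and confidence enter additively, and estimators with this behavior are called \emph{sub-Gaussian}. On heavy-tailed data least squares is not sub-Gaussian, as its error can grow polynomially in $1/\delta$.

Two lines of work address this failure. The first is statistical. Median-of-means tournaments and their relatives~\cite{LM,LL,OR} are sub-Gaussian under a \emph{small-ball condition}~\cite{Mendelson}, which says only that no linear function of the covariates is nearly always close to zero. No polynomial-time implementation of these procedures is known. The second line is computational. Following Hopkins' work on mean estimation~\cite{Hopkins}, it has produced efficient sub-Gaussian regression estimators by spectral and semidefinite methods~\cite{CHKRT,Depersin,PJL,ORT}.

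These efficient estimators require the fourth moments of the covariates, at least, to be controlled by the second. There is a natural reason. A typical algorithm passes the per-sample gradients to a robust mean estimator. The gradient at $\theta$ contains the term $XX^\top(\theta-\theta^*)$, and the variance of this term is a fourth moment. Under a small-ball condition alone, the best polynomial-time guarantee we know is that of Hsu and Sabato~\cite{HS}, in which the sum $d+\log(1/\delta)$ becomes the product $d\log(1/\delta)$. Very recently, Tajdini, Lee, Scarlett and Jamieson~\cite{TLSJ} surveyed this divide between optimality under weak assumptions and efficiency under strong ones, and their results for infinite-variance noise inherit it.

Does efficiency really require higher moments of the covariates? We show in this paper that it does not.

\subsection{Our Contributions}
Our starting point is the mean estimator of Whitehouse, Chugg, Martinez-Taboada and Ramdas~\cite{WCMR}, which refines one of Catoni and Giulini~\cite{CG}. They center the observations at a pilot estimate, truncate them to a ball of a possibly non-Euclidean norm, and balance the truncation bias against a supermartingale bound for bounded increments. We apply this scheme to regression gradients, with the current iterate as the pilot, and follow it with a spectral filter. The resulting estimator has the following properties.
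\begin{enumerate}
\item It runs in polynomial time and attains the minimax rate under a small-ball condition. The covariates need no moment beyond the second.
\item It needs only a $p$th moment of the noise for some $p>1$, and it uses neither $p$ nor a bound on that moment.
\item It tolerates misspecification, martingale dependence, and adversarial corruption of both covariates and responses.
\item It needs $n\gtrsim d+\log(1/\delta)$ observations when the covariance is known up to a constant factor. With a larger sample it needs no information about the covariance.
\end{enumerate}
In outline, if $v$ bounds the $p$th moment of the noise, $\Sigma$ is the second moment matrix of the covariates, and a fraction $\eps$ of the data is corrupted, we prove that
\[
\P\left(\|\wh\theta-\theta^*\|_\Sigma\le Kv^{1/p}\Big(\frac{d+\log(1/\delta)}{n}+\eps\Big)^{(p-1)/p}\right)\ge1-\delta,
\]
where $K$ depends only on the small-ball constants.

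The main new observation is that the gradient need not be estimated accurately. By convexity, the heavy-tailed part of a typical gradient points away from $\theta^*$, whatever weight it receives. If we discard many more points than there are atypical ones, the atypical points cannot outweigh this effect.

\subsection{Related Work on Heavy-Tailed Regression}
Exponential deviation bounds for regression under weak moment assumptions go back to Audibert and Catoni~\cite{AC}. Lugosi and Mendelson~\cite{LM} introduced tournaments. For i.i.d.\ data and $p=2$, our assumptions are essentially those of Lecu\'e and Lerasle~\cite{LL}.

Gradient descent with robust gradient estimates is due to Prasad et al.~\cite{PSBR} and Diakonikolas et al.~\cite{Sever}. It was developed for regression, under fourth or higher moments, in~\cite{CHKRT,Depersin,CATJFB,JLST}. Our algorithm belongs to this family, and its filter is the standard one~\cite{DKKLMS}. Pensia, Jog and Loh~\cite{PJL} instead filter the covariates and then apply Huber regression, assuming fourth moments and independent noise.

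The closest work for $p<2$ is~\cite{TLSJ}. It repeatedly recenters and prunes the residuals, and obtains the optimal rate adaptively in a well-specified model. It assumes a fourth moment of the covariates, and it is efficient only when its finite-variance subroutine is.

Our main probabilistic lemma is a martingale counterpart of the stability results for means in~\cite{DKP,CTBJ}. Its proof uses the barrier potential of Batson, Spielman and Srivastava~\cite{BSS} in the regularized form of~\cite{ALO}; such barriers were applied to heavy-tailed vectors in~\cite{SV}. The linear programs in Section~\ref{sec:unknown} are those used in~\cite{SWW,DH} to find sparse vectors in a subspace.

\subsection{Preliminaries}
Let $(X_i,Y_i)_{i\le n}$ take values in $\R^d\times\R$ and be adapted to a filtration $(\mathcal F_i)_{i\ge0}$. We write $\E_{i-1}$ for expectation under a regular conditional law given $\mathcal F_{i-1}$, and $\|u\|_A=\sqrt{u^\top Au}$. The following conditions are to hold almost surely for every $i$.

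\begin{ass}\label{ass:x}
There are a positive definite matrix $\Sigma$ and known constants $\alpha\in(0,1]$, $H\ge1$ such that $\E_{i-1}X_iX_i^\top\preceq\Sigma$ and
\[
\E_{i-1}\min\{\ip{u}{X_i}^2,H\}\ge\alpha\qquad\text{whenever }\|u\|_\Sigma=1 .
\]
\end{ass}

Consider i.i.d.\ data with $\Sigma=\E XX^\top$. The small-ball condition $\P(|\ip uX|\ge a\|u\|_\Sigma)\ge b$, with $a\le1$, gives $H=1$ and $\alpha=a^2b$. A fourth moment bound $\E\ip uX^4\le\beta_4\|u\|_\Sigma^4$ gives $H=\beta_4$ and $\alpha=3/4$, because $t-\min\{t,H\}\le t^2/(4H)$. By dominated convergence, every law with finite and nonsingular $\Sigma$ satisfies the assumption with $\alpha=1/2$ and some $H$.

\begin{ass}\label{ass:noise}
There are unknown $\theta^*\in\R^d$, $p\in(1,2]$ and $v>0$ such that $\xi_i:=Y_i-\ip{\theta^*}{X_i}$ satisfies
\begin{enumerate}
\item[(1)] $\E_{i-1}[\xi_iX_i]=0$, and
\item[(2)] $\E_{i-1}|\xi_i\ip{u}{X_i}|^p\le v\|u\|_\Sigma^p$ for all $u\in\R^d$.
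\end{enumerate}
\end{ass}

This holds if the noise has mean zero and $p$th moment at most $v$ given $X_i$ and the past. It also allows misspecification, since (1) is just the normal equation.

We observe $(\wt X_i,\wt Y_i)_{i\le n}$, which agrees with $(X_i,Y_i)_{i\le n}$ outside a set $O$ of at most $\eps n$ indices. The set and the replacements are chosen by an adversary who sees everything. The bound $\eps\ge0$ is known. Given $\delta\in(0,1)$, we put
\[
k:=\log(20/\delta)+\eps n .
\]

\paragraph{Notation} We write $\|\cdot\|$ for the Euclidean and operator norms, and $[n]=\{1,\dots,n\}$. The letter $C$ denotes an absolute constant and $K$ a constant depending only on $\alpha$. Both may change from line to line, and neither depends on $p$ or $H$.

\paragraph{Outline} Section~\ref{sec:main} defines the estimator and states a general bound, which Section~\ref{sec:proof} proves. Section~\ref{sec:unknown} removes all knowledge of the covariance. Section~\ref{sec:compare} compares our bounds with earlier ones and describes a computational obstruction. The two negative results are proved in the appendix.

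\section{Main Result}\label{sec:main}
To truncate a gradient we must be able to measure it. We therefore give the estimator a rough description of $\Sigma$.

\begin{definition}
A \emph{pilot geometry} consists of a norm $\|\cdot\|_\circ$ on $\R^d$ and a positive definite matrix $Q$. It is \emph{$(\gamma,\kappa)$-accurate} if
\[
\|x\|_{\Sigma^{-1}}\le\|x\|_\circ\le\gamma\|x\|_{\Sigma^{-1}}\ \text{ for all }x,\qquad\text{and}\qquad\Sigma\preceq Q\preceq\kappa\Sigma .
\]
\end{definition}

Given $Q$, one can always take $\|x\|_\circ=\sqrt\kappa\|x\|_{Q^{-1}}$ and $\gamma^2=\kappa$. In Section~\ref{sec:unknown} a non-Euclidean norm will do better.

Fix an integer $m<n$. At a point $\theta$, we compute a direction $\wh g(\theta)$ as follows.
\begin{enumerate}
\item \emph{Center and truncate.} Let $g_i=(\ip{\theta}{\wt X_i}-\wt Y_i)\wt X_i$, and let $\rho$ be the $(m+1)$th largest of the numbers $\|g_i\|_\circ$. Put $\bar g_i=g_i$ if $\|g_i\|_\circ\le\rho$, and $\bar g_i=\rho g_i/\|g_i\|_\circ$ otherwise.
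\item \emph{Filter.} Let $f_i=Q^{-1/2}\bar g_i$ and start from the weights $w_i=1$. While $F(w):=\sum_iw_if_if_i^\top$ is nonzero, find a unit vector $u$ with $u^\top F(w)u\ge\|F(w)\|/2$ and update
\[
w_i\leftarrow w_i\Big(1-\frac{\ip{u}{f_i}^2}{\max_{j:w_j>0}\ip{u}{f_j}^2}\Big).
\]
Stop just before the first update that would make $\sum_i(1-w_i)$ exceed $2m$.
\item \emph{Average.} Return $\wh g(\theta)=\frac1n\sum_iw_i\bar g_i$.
\end{enumerate}
From any starting point $\theta_0$, our estimator is
\begin{equation}\label{eq:estimator}
\theta_{t+1}=\theta_t-\eta Q^{-1}\wh g(\theta_t),\qquad\wh\theta_T=\frac1T\sum_{t=T}^{2T-1}\theta_t .
\end{equation}
All iterations use the same data. We first state a bound for a general pilot geometry and then specialize it.

\begin{theorem}[Main result]\label{thm:main}
There are constants $K,\eta>0$ depending only on $\alpha$ for which the following holds under Assumptions~\ref{ass:x} and~\ref{ass:noise}. Fix $\gamma,\kappa\ge1$ and an integer $m$ with
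\begin{equation}\label{eq:m}
K(\gamma^2d+\kappa k)\le m\le\frac{n}{KH}.
\end{equation}
With probability at least $1-\delta/2$, simultaneously for every corruption, every $(\gamma,\kappa)$-accurate pilot geometry, every $\theta_0$ and every $T\ge\kappa$,
\[
\|\wh\theta_T-\theta^*\|_\Sigma\le Kv^{1/p}\Big(\frac mn\Big)^{(p-1)/p}+Ke^{-T/(K\kappa)}\|\theta_0-\theta^*\|_\Sigma .
\]
\end{theorem}

Since the bound is uniform, the pilot geometry may be computed from the same data. The second term is smaller than the first once
\begin{equation}\label{eq:T}
T\ge K\kappa\log\big(3+n\|\theta_0-\theta^*\|_\Sigma/v^{1/p}\big).
\end{equation}
Taking $\gamma^2=\kappa$ and the smallest admissible $m$ gives the following.

\begin{corollary}[Approximately known covariance]\label{cor:known}
Suppose we are given $Q$ and $\kappa$ with $\Sigma\preceq Q\preceq\kappa\Sigma$, and that $n\ge KH\kappa(d+k)$. With probability at least $1-\delta$, for all $T$ satisfying~\eqref{eq:T},
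\[
\|\wh\theta_T-\theta^*\|_\Sigma\le Kv^{1/p}\left(\kappa\Big(\frac{d+\log(1/\delta)}{n}+\eps\Big)\right)^{(p-1)/p}.
\]
\end{corollary}

When $\alpha$, $H$ and $\kappa$ are constants, the hypothesis asks only that $n\gtrsim d+\log(1/\delta)$ and that $\eps$ be below a small constant. Note also that $H$ does not appear in the error. The rate cannot be improved, even for Gaussian covariates. Lower bounds of this form are known~\cite{CTBJ,TLSJ}, and we include a short proof for our model in Appendix~\ref{app}.

\begin{prop}\label{prop:lower}
There is an absolute constant $c>0$ such that the following holds. Let $p\in(1,2]$, $v>0$, $\delta\le1/5$ and $s:=d+\log(1/\delta)+\eps n\le n$. For every estimator $\wh\theta$, there are an i.i.d.\ model with $X_i\sim N(0,I)$ satisfying Assumption~\ref{ass:noise}, and a corruption of at most $\eps n$ points, such that
\[
\P\big(\|\wh\theta-\theta^*\|\ge cv^{1/p}(s/n)^{(p-1)/p}\big)>\delta .
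\]
\end{prop}

\begin{remark}
Each filter update sets one more weight to zero. Computing $\wh g(\theta)$ therefore takes $n$ norm evaluations and at most $2m+1$ approximate top eigenvectors. With the pilot geometries used in this paper, the total time is polynomial in $n$, $d$ and the logarithm in~\eqref{eq:T}. This is what we mean by polynomial time. A logarithmic dependence on the initial distance is usual for descent methods.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
The estimator commutes with linear changes of variables, so we assume that $\Sigma=I$. Write $\Delta=\theta-\theta^*$. For $i\notin O$,
\begin{equation}\label{eq:split}
g_i=W_i+a_iX_i,\qquad\text{where }W_i:=-\xi_iX_i\text{ and }a_i:=\ip{\Delta}{X_i}.
\end{equation}

We first explain the idea. The vector $a_iX_i$ may have infinite variance. After removing $m$ points its empirical second moment is finite, but as large as $(n/m)\|\Delta\|^2$. The usual guarantee for a robust mean estimator is then an error of order $\|\Delta\|$, which is too large to give descent. However, $\ip{a_iX_i}{\Delta}=a_i^2\ge0$, so reweighting these vectors never reverses their effect. The second moment bound is needed only for $O(k)$ atypical points, which then cost $\sqrt{k/m}\,\|\Delta\|$. This is small when $m$ is a large multiple of $k$.

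\subsection{Step 1: Bounding the truncated noise}
We use the following standard supermartingale bound.

\begin{lemma}\label{lem:scalar}
Let $\chi_i\in[-1,1]$ be adapted and let $\ell>0$. With probability at least $1-e^{-\ell}$,
\[
\sum_i\chi_i\le\sum_i\E_{i-1}[\chi_i+\chi_i^2]+\ell .
\]
If $\chi_i\in[0,1]$, then each of the bounds $\sum_i\chi_i\le2\sum_i\E_{i-1}\chi_i+\ell$ and $\sum_i\chi_i\ge\frac12\sum_i\E_{i-1}\chi_i-2\ell$ holds with probability at least $1-e^{-\ell}$.
\end{lemma}
\begin{proof}
Since $e^x\le1+x+x^2$ on $[-1,1]$, the process $\exp\sum_{i\le t}(\chi_i-\E_{i-1}[\chi_i+\chi_i^2])$ is a supermartingale. Markov's inequality gives the first claim. For the others, apply it to $\chi_i$ and to $-\chi_i/2$, and use $\chi_i^2\le\chi_i$.
\end{proof}

The next lemma concerns a general sequence of vectors, and we apply it both to the noise and to the covariates. It matters later that the set $S$ has size $O(k)$ rather than $O(d+k)$.

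\begin{lemma}\label{lem:trunc}
Let $W_i\in\R^d$ be adapted, with $\E_{i-1}|\ip{u}{W_i}|^p\le v\|u\|^p$ for all $u$. Let $m\ge4096(d+k)$ and $M=(vn/m)^{1/p}$. Let $\Wb_i$ be the projection of $W_i$ onto the centered Euclidean ball of radius $\sqrt mM$. With probability at least $1-3e^{-k}$, there are sets $S\subseteq E\subseteq[n]$ with $|S|\le5k$ and $|E|\le m/4$ such that:
\begin{enumerate}
\item[(a)] for all unit vectors $u$ and all $c\in[0,1]^n$,
\[
\sum_{i\notin S}c_i|\ip{u}{\Wb_i}|\le M\sqrt{12m\Big(10m+\sum_ic_i\Big)};
\]
\item[(b)] $\|W_i\|\le64\sqrt dM$ for $i\notin E$, and $\sum_{i\notin E}W_iW_i^\top\preceq1000mM^2I$;
\item[(c)] if also $\E_{i-1}W_i=0$ for all $i$, then $\|\sum_{i\notin S}\Wb_i\|\le86mM$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling, take $M=1$, so that $v=m/n$. For a predictable positive semidefinite matrix $B$, we claim that
\begin{equation}\label{eq:gauss}
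\E_{i-1}(W_i^\top BW_i)^{p/2}\le\frac{2m}{n}(\Tr B)^{p/2}.
\end{equation}
Indeed, if $Z\sim N(0,B)$, then $\E_Z|\ip Zx|^p\ge\frac12(x^\top Bx)^{p/2}$ and $\E\|Z\|^p\le(\Tr B)^{p/2}$. The claim follows by applying the moment assumption with $u=Z$.

For a positive semidefinite matrix $V$, define the potential
\[
\Phi(V)=\min_{s>\|V\|}\big\{s+m\Tr(sI-V)^{-1}\big\}.
\]
Then $\Phi(V)\ge\|V\|$ and $\Phi(0)=2\sqrt{md}\le2m$. Set $V_0=0$. Given $V_{i-1}$, let $s_i$ be the minimizer in $\Phi(V_{i-1})$ and let $R_i=(s_iI-V_{i-1})^{-1}$. This matrix is predictable, and the first-order condition for $s_i$ reads $\Tr(mR_i^2)=1$. Define
\[
z_i=\sqrt m\,\|R_i\Wb_i\|,\qquad b_i=\max\{1,2z_i\},\qquad V_i=V_{i-1}+\one\{z_i\le m/k\}\frac{\Wb_i\Wb_i^\top}{b_i},
\]
and let $S=\{i:z_i>m/k\}$.

Put $\zeta_i=\min\{z_i^2,z_i,m/k\}$. Since $\zeta_i\le z_i^p$, \eqref{eq:gauss} gives $\E_{i-1}\zeta_i\le2m/n$. Lemma~\ref{lem:scalar}, applied to $k\zeta_i/m$, shows that $\sum_i\zeta_i\le5m$ with probability at least $1-e^{-k}$. We work on this event. For $i\in S$ we have $\zeta_i=m/k$, so $|S|\le5k$. For $i\notin S$ we have $b_i-1\le2\zeta_i$, so
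\begin{equation}\label{eq:b}
\sum_{i\notin S}(b_i-1)\le10m .
\end{equation}

Truncation ensures that $\Wb_i^\top R_i\Wb_i\le\|\Wb_i\|\|R_i\Wb_i\|\le z_i\le b_i/2$. Hence $V_i\prec s_iI$, and for $i\notin S$ the Sherman--Morrison formula gives
\[
\Phi(V_i)-\Phi(V_{i-1})\le\frac{m\|R_i\Wb_i\|^2}{b_i-\Wb_i^\top R_i\Wb_i}\le\frac{2z_i^2}{b_i}\le2\zeta_i .
\]
Summing, we get $\|V_n\|\le12m$. By Cauchy--Schwarz, the left side of (a) is at most $(u^\top V_nu)^{1/2}(\sum_{i\notin S}c_ib_i)^{1/2}$. Together with~\eqref{eq:b}, this proves (a).

By~\eqref{eq:gauss} with $B=I$, the event $\|W_i\|>64\sqrt d$ has conditional probability at most $m/(32n)$. By Lemma~\ref{lem:scalar}, with probability at least $1-e^{-k}$ it occurs for at most $m/16+k$ indices. Let $E$ consist of these indices, those in $S$, and those with $b_i>81$. By~\eqref{eq:b}, $|E|\le m/16+6k+m/8\le m/4$. Outside $E$ we have $W_i=\Wb_i$, because $64\sqrt d\le\sqrt m$. So $\sum_{i\notin E}W_iW_i^\top\preceq81V_n$, which proves (b).

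For (c), fix a $\frac12$-net of the unit sphere with at most $5^d$ points. For $u$ in the net, let $\chi_i$ be $\ip{u}{W_i}$ truncated to $[-1,1]$. Its bias $|\E_{i-1}\chi_i|$ and its second moment $\E_{i-1}\chi_i^2$ are both at most $\E_{i-1}|\ip{u}{W_i}|^p\le m/n$. Apply Lemma~\ref{lem:scalar} with $\ell=k+d\log5\le m$. With probability at least $1-e^{-k}$, we obtain $\sum_i\chi_i\le3m$ for every $u$ in the net.

By (a), the number $j$ of indices $i\notin S$ with $|\ip{u}{\Wb_i}|>1$ satisfies $j^2\le12m(10m+j)$, so $j\le19m$. Let $J$ consist of these indices and $E\setminus S$, so that $|J|\le20m$. Outside $S\cup J$ we have $\chi_i=\ip{u}{\Wb_i}$. Using (a) once more,
\[
\sum_{i\notin S}\ip{u}{\Wb_i}\le\sum_i\chi_i+|S|+|J|+\sum_{i\in J}|\ip{u}{\Wb_i}|\le3m+m+20m+19m=43m .
\]
Passing from the net to the sphere costs a factor of two.
\end{proof}

For the covariates we use the lemma with $p=2$ and $v=1$. In that case $M=\sqrt{n/m}$ and the truncation radius is $\sqrt n$.

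\subsection{Step 2: Bounding the curvature and the filtered second moment}

\begin{lemma}\label{lem:curv}
If $n\ge KH(d+k)$, then with probability at least $1-4e^{-k}$, every unit vector $u$ satisfies $\sum_i\min\{\ip{u}{X_i}^2,H\}\ge\alpha n/16$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:trunc}(b) to the covariates with $m_0=\lceil4096(d+k)\rceil$. It gives a set $E_0$ of size at most $m_0$ with $\sum_{i\notin E_0}X_iX_i^\top\preceq1000nI$. Consequently the function
\[
\phi(u)=\Big(\sum_{i\notin E_0}\min\{\ip{u}{X_i}^2,H\}\Big)^{1/2}
\]
is $\sqrt{1000n}$-Lipschitz. Let $\tau=\sqrt{\alpha/16000}$, fix a $\tau$-net of the sphere with at most $(3/\tau)^d$ points, and put $\ell=k+d\log(3/\tau)$. Apply Lemma~\ref{lem:scalar} to $\min\{\ip{u}{X_i}^2/H,1\}$. With probability at least $1-e^{-k}$, every $u$ in the net satisfies
\[
\phi(u)^2\ge\alpha n/2-2H\ell-Hm_0\ge\alpha n/4 .
\]
Hence $\phi\ge\sqrt{\alpha n}/2-\tau\sqrt{1000n}=\sqrt{\alpha n}/4$ on the whole sphere.
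\end{proof}

The filter has the following well-known property, whose proof we recall.

\begin{lemma}\label{lem:filter}
For every $G\subseteq[n]$ with $|G^c|\le m$, the final weights of the filter satisfy $\|F(w)\|\le4\|\sum_{i\in G}f_if_i^\top\|$.
\end{lemma}
\begin{proof}
As long as the inequality fails, $\sum_{i\in G}w_i\ip{u}{f_i}^2\le\frac12\sum_iw_i\ip{u}{f_i}^2$. The next update then removes at least as much weight from $G^c$ as from $G$. All such updates together remove weight at most $2|G^c|\le2m$, so the filter performs them all. Further updates can only decrease $\|F(w)\|$.
\end{proof}

\subsection{Step 3: Bounding $\ip{\wh g(\theta)}{\theta-\theta^*}$}
Let $M=(vn/m)^{1/p}$ and $r=mM/n=v^{1/p}(m/n)^{(p-1)/p}$. Apply Lemma~\ref{lem:trunc} to the vectors $W_i$ in~\eqref{eq:split}, obtaining sets $S\subseteq E$. Apply it to the covariates with the same $m$, and call the larger set $E'$. Let $\mathcal G$ be the event that both conclusions hold, along with that of Lemma~\ref{lem:curv}. It has probability at least $1-10e^{-k}\ge1-\delta/2$, and it depends only on the uncorrupted data.

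\begin{prop}\label{prop:step}
Suppose~\eqref{eq:m} holds with $K$ large enough, and let $\mu=\alpha/64$. There is an absolute constant $C_1\ge1$ such that, on $\mathcal G$, for every corruption, every $(\gamma,\kappa)$-accurate pilot geometry and every $\theta$,
\[
\ip{\wh g(\theta)}{\Delta}\ge\mu\|\Delta\|^2-C_1r\|\Delta\|,\qquad\|\wh g(\theta)\|_{Q^{-1}}\le C_1(r+\|\Delta\|).
\]
\end{prop}
\begin{proof}
Write $\psi_i=w_i\bar g_i=c_ig_i$ with $c_i\in[0,1]$. Truncation changes at most $m$ gradients and the filter removes weight at most $2m$, so $\sum_i(1-c_i)\le3m$. Put
\[
\Lambda=M+\frac nm\|\Delta\|=\frac nm(r+\|\Delta\|).
\]

\emph{The size of the $\psi_i$.} Let $G$ be the set of $i\notin E\cup E'\cup O$ with $a_i^2\le4000(n/m)\|\Delta\|^2$. Since $\sum_{i\notin E'}a_i^2\le1000n\|\Delta\|^2$, the last condition excludes at most $m/4$ further indices. Thus $|G^c|\le m$. For $i\in G$, Lemma~\ref{lem:trunc}(b) gives $\|W_i\|\le64\sqrt dM$ and $\|X_i\|\le64\sqrt{dn/m}$, so $\|g_i\|\le C\sqrt d\Lambda$. The definition of $\rho$ now implies
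\begin{equation}\label{eq:ball}
\|\psi_i\|\le\|\psi_i\|_\circ\le\rho\le C\gamma\sqrt d\,\Lambda\qquad\text{for all }i .
\end{equation}
Similarly,
\[
\sum_{i\in G}\bar g_i\bar g_i^\top\preceq2\sum_{i\in G}W_iW_i^\top+2\max_{i\in G}a_i^2\sum_{i\in G}X_iX_i^\top\preceq Cm\Lambda^2I\preceq Cm\Lambda^2Q .
\]
By Lemma~\ref{lem:filter} and $w_i^2\le w_i$,
\begin{equation}\label{eq:spectral}
\sum_{i=1}^n\psi_i\psi_i^\top\preceq Cm\Lambda^2Q .
\end{equation}

\emph{Three kinds of points.} Partition $[n]$ into
\[
I_1=S\cup O,\qquad I_2=\{i\notin I_1:\|W_i\|>\sqrt mM\},\qquad I_3=[n]\setminus(I_1\cup I_2).
\]
Note that $|I_1|\le6k$, $I_2\subseteq E\setminus S$ and $G\subseteq I_3$.

On $I_1$ we use Cauchy--Schwarz, \eqref{eq:spectral} and $Q\preceq\kappa I$:
\begin{equation}\label{eq:I1}
\sum_{i\in I_1}|\ip{\psi_i}{\Delta}|\le C\sqrt{\kappa km}\,\Lambda\|\Delta\| .
\end{equation}

On $I_2$, both $\psi_i$ and $\Wb_i$ are multiples of $X_i$, and $\|\Wb_i\|=\sqrt mM$. By~\eqref{eq:ball} and Lemma~\ref{lem:trunc}(a),
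\begin{equation}\label{eq:I2}
\sum_{i\in I_2}|\ip{\psi_i}{\Delta}|\le\frac{\rho}{\sqrt mM}\sum_{i\in I_2}|\ip{\Wb_i}{\Delta}|\le C\gamma\sqrt{dm}\,\Lambda\|\Delta\| .
\end{equation}

On $I_3$ we have $W_i=\Wb_i$ and $\ip{\psi_i}{\Delta}=c_i\ip{W_i}{\Delta}+c_ia_i^2$. For any set $J$ with $G\subseteq J\subseteq I_3$, the numbers $e_i=1-c_i\one\{i\in J\}$ sum to at most $4m$. Parts (c) and (a) of Lemma~\ref{lem:trunc} therefore give
\begin{equation}\label{eq:noise}
\Big\|\sum_{i\in J}c_iW_i\Big\|\le\Big\|\sum_{i\notin S}\Wb_i\Big\|+\Big\|\sum_{i\notin S}e_i\Wb_i\Big\|\le CmM=Cnr .
\end{equation}
By Lemma~\ref{lem:curv} and $m\le n/(KH)$,
\begin{equation}\label{eq:gain}
\sum_{i\in I_3}c_ia_i^2\ge\sum_{i\in I_3}c_i\min\{a_i^2,H\|\Delta\|^2\}\ge\Big(\frac{\alpha n}{16}-4mH\Big)\|\Delta\|^2\ge2\mu n\|\Delta\|^2 .
\end{equation}

\emph{Conclusion.} Combining \eqref{eq:I1}--\eqref{eq:gain} and substituting the value of $\Lambda$,
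\[
\ip{\wh g(\theta)}{\Delta}\ge2\mu\|\Delta\|^2-Cr\|\Delta\|-C\sqrt{\frac{\gamma^2d+\kappa k}{m}}\,(r+\|\Delta\|)\|\Delta\| .
\]
The square root is at most $K^{-1/2}$ and $C$ is absolute. Choosing $K\ge(C/\mu)^2$ proves the first claim.

For the second claim, \eqref{eq:spectral} and Cauchy--Schwarz give $\|\sum_{i\notin G}\psi_i\|_{Q^{-1}}\le Cm\Lambda$. Since $Q\succeq I$, \eqref{eq:noise} with $J=G$ gives
\[
\Big\|\sum_{i\in G}\psi_i\Big\|_{Q^{-1}}\le\Big\|\sum_{i\in G}c_iW_i\Big\|+\Big\|\sum_{i\in G}c_iX_iX_i^\top\Delta\Big\|\le Cnr+1000n\|\Delta\| .
\]
Add the two bounds and divide by $n$.
\end{proof}

It remains to iterate.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Work on $\mathcal G$. Let $\Delta_t=\theta_t-\theta^*$ and $\eta=\mu/(4C_1^2)$. By~\eqref{eq:estimator} and Proposition~\ref{prop:step},
\[
\|\Delta_{t+1}\|_Q^2\le\|\Delta_t\|_Q^2-2\eta\mu\|\Delta_t\|^2+2\eta C_1r\|\Delta_t\|+\frac{\eta\mu}{2}(r^2+\|\Delta_t\|^2).
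\]
Now $2C_1r\|\Delta_t\|\le\frac\mu2\|\Delta_t\|^2+2C_1^2r^2/\mu$. With $K_1=\frac12+2C_1^2/\mu^2$, we obtain
\begin{equation}\label{eq:rec}
\|\Delta_{t+1}\|_Q^2\le\|\Delta_t\|_Q^2-\eta\mu\big(\|\Delta_t\|^2-K_1r^2\big).
\end{equation}
Since $\|\Delta_t\|^2\ge\|\Delta_t\|_Q^2/\kappa$, induction gives $\|\Delta_T\|_Q^2\le\kappa\big(e^{-\eta\mu T/\kappa}\|\Delta_0\|^2+K_1r^2\big)$. Summing~\eqref{eq:rec} over $T\le t<2T$ and using convexity,
\[
\|\wh\theta_T-\theta^*\|^2\le\frac1T\sum_{t=T}^{2T-1}\|\Delta_t\|^2\le K_1r^2+\frac{\|\Delta_T\|_Q^2}{\eta\mu T}.
\]
The theorem follows because $T\ge\kappa$.
\end{proof}

\section{Rates with Unknown Covariance}\label{sec:unknown}
So far the pilot geometry has been given. We now construct one from the data. The empirical covariance will not do, since a single large observation can distort it arbitrarily. We instead use the empirical $L_1$ seminorm and its dual. For $A\subseteq[n]$, put
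\[
N_A(u)=\frac1n\sum_{i\in A}|\ip{u}{\wt X_i}|,\qquad N_A^*(x)=\sup\{\ip ux:N_A(u)\le1\}.
\]
Evaluating $N_A^*$ is a linear program. Let $D=400H\alpha^{-3/2}$. Start from $A=[n]$, and while some $i\in A$ has $N_A^*(\wt X_i)>D\sqrt d$, delete one such index. This takes at most $n^2$ linear programs. For the final set $A$, let
\[
Q=\frac{32}{\alpha n}\sum_{i\in A}\wt X_i\wt X_i^\top,\qquad\text{and define}\qquad\kappa_n=1+\frac{H^2d(k+\log d)}{n}.
\]

\begin{theorem}\label{thm:unknown}
Suppose that Assumptions~\ref{ass:x} and~\ref{ass:noise} hold and that $n\ge KH^2(d+k\sqrt d)$. There is a polynomial-time estimator of the form~\eqref{eq:estimator}, using only the data and $\alpha,H,\delta,\eps$, with the following property. With probability at least $1-\delta$, for all $T$ satisfying~\eqref{eq:T} with $\kappa=\kappa_n$,
\[
\|\wh\theta_T-\theta^*\|_\Sigma\le Kv^{1/p}\Big(\frac{d\min\{H,\kappa_n\}+k\kappa_n}{n}\Big)^{(p-1)/p}.
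\]
In particular, the error is at most $Kv^{1/p}((d+k)/n)^{(p-1)/p}$ in each of the following cases:
\begin{enumerate}
\item[(i)] $H=1$ and $n\ge K(d+k\min\{k,d\})$;
\item[(ii)] $H$ is arbitrary and $n\ge KH^2d(k+\log d)$.
\end{enumerate}
\end{theorem}

For example, take $\eps=0$ and assume a small-ball condition. Case (i) then gives the optimal rate from $n\gtrsim d$ observations for every $\delta\ge e^{-\sqrt d}$, however ill-conditioned $\Sigma$ may be.

\begin{proof}[Proof of Theorem~\ref{thm:unknown}]
The construction commutes with linear changes of variables, so again let $\Sigma=I$.

\emph{Lower bounds.} Let $B=\{i\notin O:\|X_i\|^2\le128Hd/\alpha\}$. By Markov's inequality and Lemma~\ref{lem:scalar}, with probability at least $1-e^{-k}$,
\[
|B^c|\le\frac{\alpha n}{64H}+2k\le\frac{\alpha n}{32H}.
\]
Lemma~\ref{lem:curv} then gives $\sum_{i\in B}\min\{\ip{u}{X_i}^2,H\}\ge\alpha n/32$ for all unit vectors $u$. Since $\min\{t^2,H\}\le\sqrt H|t|$, every $A\supseteq B$ satisfies
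\begin{equation}\label{eq:Nlower}
N_A(u)\ge\frac{\alpha\|u\|}{32\sqrt H},\qquad\text{and hence}\qquad N_A^*(x)\le\frac{32\sqrt H}{\alpha}\|x\| .
\end{equation}
For $x=X_i$ with $i\in B$, the right side is at most $D\sqrt d$. By induction, no index of $B$ is ever deleted. So the final set $A$ satisfies~\eqref{eq:Nlower}, and $Q\succeq I$.

\emph{Upper bound on $N_A$.} Let $\Gamma=\max_{\|u\|=1}N_A(u)$, which is finite. The stopping rule implies that $\|\wt X_i\|\le D\sqrt d\,\Gamma$ for all $i\in A$. Apply Lemma~\ref{lem:trunc}(a) to the covariates with $m_0=\lceil4096(d+k)\rceil\le n$ and all $c_i=1$. It gives a set $S_0$ of size at most $5k$ such that
\[
\sum_{i\notin S_0}|\ip{u}{\overline X_i}|\le12n\qquad\text{for all unit vectors }u,
\]
where $\overline X_i$ is the projection of $X_i$ onto the ball of radius $\sqrt n$. For $i\in A\setminus O$, the vector $X_i$ equals $\overline X_i$ times a factor of at most $1+D\Gamma\sqrt{d/n}$. Bounding the points of $A\cap(S_0\cup O)$ by their norms, we find
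\[
\Gamma\le12\Big(1+D\Gamma\sqrt{d/n}\Big)+\frac{6kD\sqrt d}{n}\,\Gamma\le12+\frac\Gamma2,
\]
where the last step uses the hypothesis on $n$. Thus $\Gamma\le24$. Together with~\eqref{eq:Nlower}, this shows that
\begin{equation}\label{eq:norm}
\|x\|\le24N_A^*(x)\le K\sqrt H\|x\|\qquad\text{for all }x .
\end{equation}

\emph{Upper bound on $Q$.} Every point of $A$ has squared norm at most $R:=(24D)^2d$. With $Z_i=X_iX_i^\top\one\{\|X_i\|^2\le R\}$, it follows that
\[
\sum_{i\in A}\wt X_i\wt X_i^\top\preceq\sum_{i=1}^nZ_i+kRI .
\]
We use the matrix Freedman inequality~\cite{Tropp}: if symmetric $d\times d$ martingale differences $U_i$ satisfy $\lambda_{\max}(U_i)\le R$ and $\|\sum_i\E_{i-1}U_i^2\|\le\sigma^2$ almost surely, then
\[
\P\Big(\lambda_{\max}\Big(\sum_iU_i\Big)\ge t\Big)\le d\exp\Big(-\frac{t^2/2}{\sigma^2+Rt/3}\Big).
\]
Take $U_i=Z_i-\E_{i-1}Z_i$, $\sigma^2=nR$ and $t=n+3R(k+\log d)$. With probability at least $1-e^{-k}$ we get $\sum_iZ_i\preceq(n+t)I$. Therefore $Q\preceq\kappa I$ with $\kappa:=K\kappa_n$.

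\emph{Conclusion.} The events above fail with total probability at most $9e^{-k}\le\delta/2$. If $H\le\kappa_n$, take $\|\cdot\|_\circ=24N_A^*$. Otherwise take $\|\cdot\|_\circ=\sqrt\kappa\|\cdot\|_{Q^{-1}}$. By~\eqref{eq:norm}, the pilot geometry is $(\gamma,\kappa)$-accurate with $\gamma^2=K\min\{H,\kappa_n\}$. Let $m$ be the smallest integer satisfying the left inequality in~\eqref{eq:m}. For a constant $K_2$ depending only on $\alpha$, the bound $\log d\le\sqrt d$ gives
\[
Hm\le K_2\Big(H^2d+Hk+\frac{H^3k\sqrt d\,(k\sqrt d+d)}{n}\Big).
\]
So the right inequality in~\eqref{eq:m} holds if the constant in the hypothesis on $n$ is large enough. Theorem~\ref{thm:main} now gives the main claim.

In case (i), the hypothesis on $n$ holds because $k\sqrt d\le d+k\min\{k,d\}$. Moreover, $k\log d\le k^2+d$ gives $k\kappa_n\le k+d+2dk^2/n\le3(d+k)$. In case (ii), the hypothesis holds because $k\ge1$, and $\kappa_n\le2$.
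\end{proof}

\section{Bound Comparison and Computational Limits}\label{sec:compare}

\paragraph{Comparing the Bounds}
The table below summarizes the guarantees for uncorrupted data, above each method's sample size threshold. We set $v=1$ and $L=\log(1/\delta)$, and treat small-ball and moment ratios as constants.

\begin{center}\small
\begin{tabular}{llll}
\hline
Method & Covariates & Error & Polynomial time\\
\hline
Tournaments and relatives \cite{LM,LL,OR} & small ball & $((d+L)/n)^{1/2}$ & not known\\
Median of least squares fits \cite{HS} & small ball & $(dL/n)^{1/2}$ & yes\\
Spectral, semidefinite \cite{CHKRT,Depersin,PJL} & $\ge4$ moments & $((d+L)/n)^{1/2}$ & yes\\
Residual pruning \cite{TLSJ} & 4 moments & $((d+L)/n)^{(p-1)/p}$ & if its subroutine is\\
This paper & small ball & $((d+L)/n)^{(p-1)/p}$ & yes\\
\hline
\end{tabular}
\end{center}

We also improve on earlier work when a fourth moment exists. The rate in~\cite{TLSJ} has a constant independent of the moment ratio $\beta_4$. In Corollary~1 of that paper it is reached by an inefficient estimator, from a sample of order at least $\beta_4^3d\log(d/\delta)$. Theorem~\ref{thm:unknown}(ii) reaches the same rate, with an absolute constant, in polynomial time from a sample of order $\beta_4^2d\log(d/\delta)$.

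\paragraph{The Price of an Unknown Covariance}
Theorem~\ref{thm:unknown} asks for more data than Corollary~\ref{cor:known} when $\delta$ is very small. We now give evidence that some such price is unavoidable. A related statistical query barrier is known for adversarial corruption~\cite{DKS}.

Fix $a,b\in(0,1)$, and let $d=\lfloor n^a\rfloor$ and $q=n^{b-1}$. The \emph{noisy planted sparse vector problem} is to decide whether $n+1$ independent vectors in $\R^{d+1}$ are standard Gaussian or planted. In the planted case there is a hidden, uniformly random unit vector $\nu$. Each sample is standard Gaussian on $\nu^\perp$, and its independent component along $\nu$ is
\begin{equation}\label{eq:planted}
\sqrt{1-n^{-2}}\,B+G/n,
\end{equation}
where $G\sim N(0,1)$ and, independently, $B=\pm q^{-1/2}$ with probability $q/2$ each and $B=0$ otherwise.

When $a+b>3/2$, low-degree tests fail even without the noise $G/n$~\cite{MW}. Lattice methods solve the noiseless problem~\cite{ZSWB}, but are not known to tolerate inverse polynomial noise. The hardness of the noisy problem in this range is a conjecture. The following reduction is unconditional.

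\begin{prop}\label{prop:hard}
Consider uncorrupted i.i.d.\ data satisfying Assumptions~\ref{ass:x} and~\ref{ass:noise} with $p=2$, $H=4$ and $\alpha=3/4$. Suppose that a polynomial-time estimator, given only the data, $v$ and $\delta$, satisfies $\|\wh\theta-\theta^*\|_\Sigma^2\le Cv$ with probability $1-\delta$ whenever $n\ge C(d+\log(1/\delta))$. Then, for all $a,b\in(0,1)$, the noisy planted sparse vector problem can be solved in polynomial time with error probability $o(1)$.
\end{prop}

\section{Summary and Conclusion}
We have shown that a small-ball condition suffices for optimal heavy-tailed regression in polynomial time. The estimator truncates and filters gradients around a moving pilot. It adapts to the moments of the noise, and it tolerates dependence and corruption. The analysis uses the sign of the heavy-tailed part of the gradient in place of its variance.

Several questions remain. For unknown covariance we have not determined the exact sample size at which efficient estimation becomes optimal. If $d=n^a$ and $\log(1/\delta)=n^b$ with $a,b<1$, our estimator succeeds when $b+\min\{a,b\}<1$, while the conjectured obstruction begins at $a+b>3/2$. Our constants are large, and we have not studied practical performance. Finally, Assumption~\ref{ass:x} asks each covariate to be nondegenerate given the past, which excludes autoregressions. A version for blocks of observations would be a natural next step.

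\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
By a standard packing bound, there is a $1$-separated set $U$ of unit vectors with $j:=\lfloor\log_2|U|\rfloor\ge\max\{1,c'd\}$, where $c'>0$ is absolute. For a small absolute constant $c_0\le1/12$, let $q=c_0s/n$ and $M=\frac13(v/q)^{1/p}$. For $u\in U$, consider the model
\[
X\sim N(0,I),\qquad Y=MB\operatorname{sign}\ip uX,
\]
where $B$ is an independent Bernoulli$(q)$ variable. Condition (1) of Assumption~\ref{ass:noise} holds with $\theta^*=\sqrt{2/\pi}\,qMu$. For a unit vector $w$, the $L_p$ norm of $\xi\ip wX$ is at most $Mq^{1/p}+\sqrt3\|\theta^*\|\le3Mq^{1/p}=v^{1/p}$, so condition (2) holds too.

The parameters of these models are separated by $\sqrt{2/\pi}\,qM$, which is of order $v^{1/p}(s/n)^{(p-1)/p}$. Say that the estimator fails if its error is at least half this separation. Draw $u$ uniformly from $U$ and let $Z=\sum_iB_i$, so that $\E Z=c_0s$. The adversary sets all responses to zero if $Z\le\eps n$, and otherwise does nothing.

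Condition on the $X_i$, the $B_i$ and the randomness of the estimator. As $u$ varies, the observed data take at most $2^Z$ values, and only one value if $Z\le\eps n$. Each value leads to success for at most one $u$. So the conditional failure probability is at least $1/2$ on the event $\mathcal A=\{Z<j\}\cup\{Z\le\eps n\}$.

If $d\ge s/3$ or $\eps n\ge s/3$, Markov's inequality gives $\P(\mathcal A)\ge1/2$ for $c_0$ small enough. The failure probability is then at least $1/4>\delta$. Otherwise $\log(1/\delta)\ge s/3$, and
\[
\P(\mathcal A)\ge(1-q)^n\ge e^{-2c_0s}\ge\sqrt\delta .
\]
The failure probability is then at least $\sqrt\delta/2>\delta$. In both cases, some fixed $u$ has failure probability greater than $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Write each sample as $(X,Y)\in\R^d\times\R$. Run the estimator on the first $n$ samples with $v=8/n$ and $\delta=n^{-15qn}$, and note that $d+\log(1/\delta)=o(n)$. Answer ``planted'' if it halts within its polynomial time bound and the last sample satisfies $|Y-\ip{\wh\theta}{X}|\le n^{-1/4}$. In the Gaussian case, the last response is a standard normal variable independent of everything else, so this answer has probability $o(1)$.

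In the planted case, $|\nu_{d+1}|\ge n^{-1/2}$ with probability $1-o(1)$, because $d=o(n)$. Fix such a $\nu$ and call the planted law $P_1$. Let $P_0$ be the same law, except that $B$ in~\eqref{eq:planted} takes the values $\pm q^{-1/2}$ with total probability $n^{-7}$ instead of $q$.

We check that $P_0$ satisfies the assumptions. Every linear function of $(X,Y)$ has the form $\sigma G'+\tau B$, where $G'$ is standard normal, independent of $B$, and $|\tau|\le n\sigma$. Since $q\ge1/n$, its fourth moment is at most $(3+o(1))\sigma^4$. Hence all linear functions have kurtosis at most $4$ for large $n$, and Assumption~\ref{ass:x} holds with $H=4$ and $\alpha=3/4$. Let $\theta^*$ be the least squares parameter of $P_0$. Comparing it with $-(\nu_1,\dots,\nu_d)/\nu_{d+1}$ gives
\[
\E\xi^2\le\E\ip{\nu}{(X,Y)}^2/\nu_{d+1}^2\le2/n .
\]
By Cauchy--Schwarz, Assumption~\ref{ass:noise} holds with $v=8/n$. Also $\|\theta^*\|_\Sigma^2\le\E Y^2\le2$, so the time bound is polynomial in $n$.

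Now regard the variables $B_i$ as part of the sample space. Under $P_1^n$, at most $2qn$ of them are nonzero with probability $1-o(1)$. On that event, the likelihood ratio of $P_1^n$ to $P_0^n$ is at most $n^{14qn}$. So the guarantee of the estimator for $P_0$ fails under $P_1^n$ with probability at most $o(1)+n^{14qn}\delta=o(1)$.

When the guarantee holds, $\E_{P_0}(Y-\ip{\wh\theta}{X})^2=O(1/n)$. The total variation distance between $P_0$ and $P_1$ is at most $q=o(1)$. By Markov's inequality, the test therefore answers ``planted'' with probability $1-o(1)$.
\end{proof}

\end{document}
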